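\documentclass{amsart}
\usepackage{amssymb}

\title{Stable rank and weight in the $K$-theory of a field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{RankTheorem}{Theorem~\ref{thm: rank}}
\newtheorem*{UnitsTheorem}{Theorem~\ref{thm: units}}
\newtheorem*{CoalgebraTheorem}{Theorem~\ref{thm: coalgebra}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Gbar}{\overline{\mathcal{G}}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\kk}{\mathbf{k}}
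\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}

\newcommand{\RankText}{Let $F$ be a field and let $k\ge 1$. For every $w$,
\[
K^{(w)}_{w+k}(F)\subseteq \Rcal_r K_{w+k}(F),
\qquad\text{where } r=k+\left\lceil \tfrac14(3k)^{2/3}\right\rceil .
\]
If $k\le 4$, the inclusion holds with $r=k+1$.}

\newcommand{\UnitsText}{For every field $F$ and every $j\ge1$, the group
$H^j(N)_w$ vanishes if $w<\nu(j)$. In particular, it vanishes if
$j>\frac12(3w)^{2/3}$.}

\newcommand{\CoalgebraText}{For every infinite field $F$ and every $j\ge 1$,
the Lie coalgebra cohomology $H^j(\Gbar)$ vanishes in weights $w<\nu(j)$.}

\begin{document}

\begin{abstract}
Rognes conjectured that the stable rank filtration of the rational $K$-theory
of a field agrees with the weight filtration. The conjecture predicts that a
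class of weight $w$ in $K_{w+k}(F)$ has stable rank at most $k+1$. We prove
that, for every field and every $w$, it has stable rank at most
$k+O(k^{2/3})$, and at most $k+1$ if $k\le4$. This follows from a vanishing
theorem for motivic cohomology modulo units, which is an asymptotic form of
Goncharov's freeness conjecture. The proof uses the filtered bar construction
of Arone and Lesh to build an algebra of universal Chern classes.
\end{abstract}

\maketitle

\section{Introduction}

Recall that the $K$-theory spectrum $K$ of a field $F$ is the infinite
delooping of $\coprod_r B\GL_r(F)$. The rank of a vector space induces the
\emph{stable rank filtration}
\[
\Rcal_1K\to\Rcal_2K\to\cdots\to K,
\]
which is due to Rognes~\cite{Rog92}. Arone and Lesh defined such a filtration
for any augmented special $\Gamma$-space~\cite{AL10}, and showed that it comes
from a filtration of a bar construction~\cite{AL22}. Their aim was to exhibit
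the filtration of topological $K$-theory as a resolution that begins with line
bundles. In this paper we use their construction to study algebraic $K$-theory
relative to line bundles, and we apply the result to the comparison of rank
with weight.

Throughout the paper, spectra and $K$-groups are rationalized. Let
$\Rcal_rK_d(F)$ be the image of $\pi_d\Rcal_rK$ in $K_d(F)$, and let
$K_d^{(w)}(F)\cong H^{2w-d}(F,\Q(w))$ be the Adams eigenspace of weight~$w$.
Rognes conjectured \cite[Conjecture~1.3]{Rog21} that
\begin{equation}\label{eq: Rognes}
\Rcal_{k+1}K_d(F)=\bigoplus_{w\ge d-k}K_d^{(w)}(F).
\end{equation}
The inclusion of the left side in the right side would imply
Beilinson--Soul\'e vanishing. Our subject is the other inclusion. It says that
the rank needed to represent a class in $K^{(w)}_{w+k}(F)$ is at most $k+1$,
however large $w$ may be.

For $k=0$ this is the classical fact that $K^{(w)}_w(F)$ is generated by
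symbols. For $k=1$, Bolbachan has described these groups by dilogarithms in
characteristic zero~\cite{Bol}. For general $k$, the connectivity theorem of
Galatius, Kupers and Randal-Williams~\cite{GKRW} gives the bound
$\lceil (w+k)/2\rceil$, and we know of no earlier bound that is independent
of~$w$. Kupers and Sierra recently disproved a stronger form of the
conjecture, which concerns the spectral sequence of the filtration~\cite{KS}.
Their example does not contradict~\eqref{eq: Rognes}. Our main theorem gives
the predicted inclusion up to a term of lower order.

\begin{RankTheorem}
\RankText
\end{RankTheorem}

The bound is asymptotically sharp. Indeed, for a number field the group
$K_{2k+1}^{(k+1)}(F)$ injects into $\pi_{2k+1}(K/\Rcal_kK)$ \cite[\S1.1]{KRS2},
and it is nonzero if the field has a complex place.

Theorem~\ref{thm: rank} comes from a statement about motivic complexes. Let
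$A=\bigoplus_w A_w$ be the graded algebra with
$H^j(A)_w=H^j(F,\Q(w))$. It is an algebra over the exterior algebra $\Lambda$
on $F^\times_\Q$, and we set
\[
N=A\otimes^{\mathbb L}_\Lambda\Q .
\]
The groups $H^j(N)_a$ are the generators of the minimal free resolution of $A$
over~$\Lambda$. Thus the motivic complex of weight $w$ is quasi-isomorphic to
a complex with terms $H^j(N)_a\otimes\Lambda^{w-a}F^\times_\Q$. Goncharov's
conjectures \cite{Gon95} predict that in positive weights only $j=1$ occurs,
with $H^1(N)_a$ spanned by classical polylogarithms. The vanishing for $j\ge2$
corresponds to his freeness conjecture. The obvious vanishing range is $j>w$,
in weight~$w$. We prove a sublinear one.

Let $\nu(j)$ be the sum of the first $j$ terms of the sequence
$2,3,3,4,4,4,5,5,5,5,\ldots$, so that $\nu$ takes the values
$2,5,8,12,16,20,25,\ldots$.

\begin{UnitsTheorem}
\UnitsText
\end{UnitsTheorem}

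One consequence is that the bar construction of $A$ has no cohomology in
weight $w$ above degree $w/4$ (Corollary~\ref{cor: bar}). The $K(\pi,1)$
conjecture of Bloch and Kriz \cite{BK} predicts that it has none above
degree zero.

The proof of Theorem~\ref{thm: units} has two parts. The first is
topological. We construct the universal graded algebra that receives a total
Chern class from $\coprod_r B\GL_r(F)$, with $c_i$ vanishing in ranks
below~$i$. The filtered bar construction shows that its indecomposables in
weight $w$ are $K/\Rcal_{w-1}K$. Tensoring with line bundles preserves rank,
so we can divide by this action. The result is an algebra $B$ that surjects
onto $N$ in cohomology. The lowest generators of $B$ form the
\emph{Goncharov Lie coalgebra} $\Gcal$ of Kupers, Rudenko and
Sierra~\cite{KRS1}, modulo its part of weight one. We write
$\Gbar=\Gcal/\Gcal_1$. The action of units on the rank filtration is also used
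in \cite[\S9]{KRS1}.

The second part is combinatorial, and it is the key technical result of the
paper.

\begin{CoalgebraTheorem}
\CoalgebraText
\end{CoalgebraTheorem}

To prove it, we degenerate $\Gbar$ to a quotient of an explicit Lie coalgebra
of words, by a variant of Goncharov's depth filtration~\cite{Gon01}. We use
only correlators with a single block of zeros, which correspond to the
functions $\mathrm{Li}_{m,1,\ldots,1}$ emphasized by Charlton, Radchenko and
Rudenko~\cite{CRR}. The case $j=2$, $w=4$ is the counterpart of a known
formula in weight four~\cite{GR}.

Our results fall short of the conjectures. We do not obtain $r=k+1$ for
$k\ge5$, and we prove nothing about Beilinson--Soul\'e vanishing. The argument
does show that the exact inclusion would follow from the vanishing of
$H^j(\Gbar)$ for $j\ge2$, a statement about explicit generators and relations
(Remark~\ref{rem: exact}).

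The paper is organized as follows. Section~\ref{sec: background} collects the
results that we quote. In Section~\ref{sec: universal} we construct the
algebra of universal Chern classes, and in Section~\ref{sec: motivic} we
compare it with motivic cohomology. In Section~\ref{sec: main} we prove the
main theorems, assuming Theorem~\ref{thm: coalgebra}.
Section~\ref{sec: strategy} reduces that theorem to an estimate for tensor
coalgebras, which is proved in Section~\ref{sec: chessboard}.

\bigskip
\noindent{\bf Notation}

\smallskip
We work in $\infty$-categories, so limits, colimits and tensor products are
derived. We write $\Q[Y]$ for the rational chains on a space~$Y$. An element
of weight $w$ and homological degree $d$ has \emph{codegree} $j=2w-d$, and
$H^j(B)_w=\pi_{2w-j}B_w$. The rational $K$-groups of a finite field vanish in
positive degrees, so the theorems are trivial for such a field. From now on
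$F$ is infinite.

\section{Background on rank filtrations and graded algebras}
\label{sec: background}

In this section we recall the filtered bar construction, fix our conventions
for graded algebras, and state the theorems on general linear groups that we
need.

A \emph{ranked monoid} is an $E_\infty$-space $M=\coprod_{r\ge0}M_r$ over
$\mathbb N$ with $M_0\simeq *$. This is the same as an augmented special
$\Gamma$-space. Let $\kk M$ be its rationalized infinite delooping, and let
$\Ccal$ be the free $E_\infty$-space monad. Arone and Lesh prove
\cite[\S5]{AL22} that the $m$-th stage of the stable rank filtration is
\[
\Rcal_m\kk M\simeq \kk\left|\Ccal\Rcal_m\Ccal^\bullet M\right| ,
\]
where on the right $\Rcal_m$ takes the part of rank at most~$m$. We use their
result in the following form. The functor $\Rcal_m\kk$ preserves sifted
colimits, and for a set $Y$ graded by positive integers it takes $\Ccal Y$ to
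the subspace $\Q[Y_{\le m}]$ of $\kk\Ccal Y=\Q[Y]$.

Ranked monoids are freely generated under sifted colimits by the objects
$\Ccal Y$ with $Y$ finite. So to construct a map, or a cofiber sequence, of
functors that preserve sifted colimits, it suffices to do so on these objects.

A \emph{graded algebra} is a connective commutative differential graded
$\Q$-algebra $B=\bigoplus_{w\ge0}B_w$, with an extra grading by weight, such
that $B_0=\Q$. Its derived indecomposables are denoted $Q(B)$. The functor $Q$
preserves colimits. By induction on weight, $B$ has a minimal model
$(\Sym V,d)$, where $V=H^*Q(B)$ and $d$ is decomposable. For a Lie coalgebra
$\Ecal$ graded by positive weights, $C^\bullet(\Ecal)$ denotes the
Chevalley--Eilenberg algebra, with $\Ecal$ in codegree one. Its cohomology is
$H^*(\Ecal)$.

Now let $M=\coprod_r B\GL_r(F)$, let $K=\kk M$, and let $R=\Q[M]$, a graded
algebra with weight equal to rank. The filtration $\Rcal_rK$ agrees with that
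of Rognes \cite[Remark~8.4]{GKRW}. The $E_\infty$-group $P=BF^\times$ acts on
$M$ by tensor product, so each $\Rcal_rK$ is a module over $\Q[P]$.

\begin{theorem}[{\cite[Theorems A and B]{GKRW}}]\label{thm: GKRW}
For $n\ge2$, the complex $Q(R)_n$ is $(2n-1)$-connective. That is,
$H^jQ(R)_n=0$ for $j\ge2$.
\end{theorem}

The Goncharov Lie coalgebra is $\Gcal=\bigoplus_{n\ge1}H^1Q(R)_n$. Up to sign,
its cobracket $\delta$ is the component $\Gcal\to\Lambda^2\Gcal$ of the
differential in a minimal model of~$R$. We need the following part of its
known description.

\begin{theorem}[{\cite[Theorems C.a and C.b]{KRS1}}]\label{thm: KRS}
The group $\Gcal_n$ is spanned by correlators $\Cor(x_0,\ldots,x_n)$, with
$x_i\in F$, which are read as zero when all the $x_i$ are equal. They have the
following properties.
\begin{enumerate}
\item They are invariant under translation and under cyclic permutation of the
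entries.
\item For $0<p<n$, we have
$\sum_\sigma\Cor(x_0,x_{\sigma(1)},\ldots,x_{\sigma(n)})=0$, where the sum is
over the $(p,n-p)$-shuffles.
\item For nonconstant tuples $x$ and $y$, the difference $\Cor(x)-\Cor(y)$ is
a signed sum of terms $\Cor(0,z_1,\ldots,z_n)$, in which each $z_i$ has the
form $(x_a-x_b)/(y_a-y_b)$ with $y_a\ne y_b$.
\item With indices taken modulo $n+1$,
\[
\delta\Cor(x_0,\ldots,x_n)=\sum_{a=0}^n\sum_{i=1}^{n-1}
\Cor(x_a,\ldots,x_{a+i})\wedge\Cor(x_a,x_{a+i+1},\ldots,x_{a+n}).
\]
\end{enumerate}
\end{theorem}

Finally, we recall motivic cohomology. For a connected smooth $F$-scheme $X$,
put $\mathbf A(X)_w=R\Gamma(X,\Q(w))[2w]$. These complexes form a presheaf of
graded algebras, obtained from the free commutative algebra on the Tate motive
$\Q(1)[2]$. We set $A=\mathbf A(\operatorname{Spec}F)$. Then $A_w$ is
$w$-connective, $A_1$ is $F^\times_\Q$ in degree one, and $\Lambda=\Sym(A_1)$.
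The graded algebra $N=A\otimes_\Lambda\Q$ satisfies $N_1\simeq0$.

\section{Universal Chern classes and the bar construction}
\label{sec: universal}

In this section we associate a graded algebra $\Ucal M$ to any ranked
monoid~$M$. The main point is that its indecomposables are the quotients
of $\kk M$ by the stable rank filtration.

\begin{definition}
Let $c_i$ be a variable of weight $i$ and degree zero. For a graded algebra
$B$, let
\[
\Pol(B)_r=\Map\left(\Q[c_1,\ldots,c_r],B\right)
\simeq\prod_{i=1}^r\Omega^\infty B_i .
\]
We regard a point as a polynomial $1+c_1t+\cdots+c_rt^r$. Multiplication of
polynomials makes $\Pol(B)=\coprod_r\Pol(B)_r$ a ranked monoid.
\end{definition}

Mapping spaces between polynomial algebras on generators of degree zero are
discrete. Hence identities between symmetric functions give coherent structure
on $\Pol(B)$. (Alternatively, one can replace $B$ by a simplicial commutative
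algebra, for which all of the formulas hold strictly.) Write the polynomial
formally as $\prod_{a=1}^r(1+x_at)$, and put $\widehat B=\prod_wB_w$. We use
three structures.
\begin{itemize}
\item The group $\Omega^\infty B_1$ acts on the ranked monoid $\Pol(B)$. An
element $\xi$ replaces each $x_a$ by $x_a+\xi$.
\item The Chern character
$\ch=\sum_ae^{x_a}\colon\Pol(B)\to\Omega^\infty\widehat B$ is additive. It
converts the action of $\xi$ into multiplication by $e^\xi$.
\item The top coefficients $c_r\colon\Pol(B)_r\to\Omega^\infty B_r$ are
multiplicative.
\end{itemize}

The functor $\Pol$ preserves limits and filtered colimits, so it has a left
adjoint~$\Ucal$. On a free ranked monoid, $\Ucal(\Ccal Y)$ is the polynomial
algebra on classes $c_i(y)$, where $y\in Y$ and
$1\le i\le\operatorname{rank}y$. The unit $M\to\Pol(\Ucal M)$ gives natural
maps of spectra $\ch_w\colon\kk M\to(\Ucal M)_w$, and a natural map of graded
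algebras $e\colon\Q[M]\to\Ucal M$ defined by the top coefficients.

\begin{proposition}\label{prop: indecomposables}
For $w\ge1$, the map $\ch_w$ induces a natural equivalence
\[
\kk M/\Rcal_{w-1}\kk M\xrightarrow{\ \simeq\ }Q(\Ucal M)_w .
\]
There is also a natural equivalence
$Q(\Q[M])_w\simeq\Rcal_w\kk M/\Rcal_{w-1}\kk M$, under which $Q(e)_w$ is the
map induced by $\Rcal_w\kk M\to\kk M$.
\end{proposition}

\begin{proof}
All of the functors preserve sifted colimits, so we may restrict to
$M=\Ccal Y$ with $Y$ finite. There they take values in ordinary vector spaces.
By Newton's identities, $\ch_w(y)$ is congruent modulo decomposables to
$(-1)^{w-1}c_w(y)/(w-1)!$ if $y$ has rank at least $w$, and it is decomposable
otherwise. Hence
\[
0\to\Q[Y_{\le w-1}]\to\Q[Y]\xrightarrow{\ \ch_w\ }Q(\Ucal M)_w\to0
\]
is exact, which proves the first statement. The space $Q(\Q[M])_w$ has basis
$Y_w$, and $e(y)=c_w(y)$ for $y\in Y_w$. So $Q(e)_w$ is an isomorphism onto
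the subspace $\Q[Y_{\le w}]/\Q[Y_{\le w-1}]$, which proves the second.
\end{proof}

Combining the proposition with Theorem~\ref{thm: GKRW} gives the following.

\begin{corollary}\label{cor: connective}
For $w\ge2$, the spectrum $K/\Rcal_{w-1}K$ is $(2w-1)$-connective, and the map
$Q(R)_w\to K/\Rcal_{w-1}K$ identifies its homotopy group in degree $2w-1$
with~$\Gcal_w$.
\end{corollary}

\section{Motivic cohomology modulo units}
\label{sec: motivic}

We return to $M=\coprod_rB\GL_r(F)$. In this section we show that the motivic
Chern classes are coherently compatible with sums and with tensoring by line
bundles. We then use them to map a quotient of $\Ucal M$ onto~$N$. The group
$P$ acts on $\Pol(A)$ through the first Chern class $P\to\Omega^\infty A_1$.

\begin{proposition}\label{prop: chern}
There is a $P$-equivariant map of ranked monoids $c\colon M\to\Pol(A)$ whose
components are the motivic Chern classes.
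\end{proposition}

\begin{proof}
We construct $c$ as a map of presheaves on connected smooth affine
$F$-schemes. Let $\mathbf M=\coprod_rB\GL_r$ and $\mathbf P=B\mathbb G_m$, and
let $\mathbf M'=\coprod_rB(\Sigma_r\ltimes\mathbb G_m^r)$ be the presheaf of
monomial matrices. Since $\mathbf M'=\Ccal\mathbf P$, it is the free ranked
monoid with $\mathbf P$-action on one point of rank one. The point $1+0t$ of
$\Pol(\mathbf A)_1$ therefore determines an equivariant map
$\mathbf M'\to\Pol(\mathbf A)$. It takes a sum of line bundles $L_a$ to
$\prod_a(1+c_1(L_a)t)$.

We claim that this map extends uniquely over $\mathbf M$. View ranked monoids
as $\Gamma$-objects, and resolve the action of $\mathbf P$ by its bar
construction. This writes the space of equivariant maps
$\mathbf M\to\Pol(\mathbf A)$ as a limit of the spaces
\[
\Map\left(\mathbf P^a\times\mathbf M_{r_1}\times\cdots\times\mathbf M_{r_b},\
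\Omega^\infty\mathbf A_i\right),
\]
and compatibly for $\mathbf M'$. The source here is $BG$, where $G$ is a
product of general linear groups. Let $T$ be the diagonal torus of $G$ and $W$
its Weyl group. The motivic cohomology of $BG$ is polynomial over that of $F$
on the Chern classes (see~\cite{Pus}). It is therefore the ring of
$W$-invariants in the motivic cohomology of $BT$. With rational coefficients,
so is the motivic cohomology of $B(W\ltimes T)$. Hence restriction from
$\mathbf M$ to $\mathbf M'$ is an equivalence on each term of the limit, which
proves the claim.

The components of the extension are the Chern classes, because they have the
correct restrictions to the diagonal tori. We obtain $c$ by evaluating
on~$F$.
\end{proof}

\begin{lemma}\label{lem: character}
The map $\ch\circ c$ induces an equivalence $K\simeq\widehat A$ of modules over
$\Q[P]\simeq\widehat\Lambda$, which identifies $K^{(w)}_*(F)$ with $\pi_*A_w$.
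Consequently it induces an equivalence $K_{hP}\simeq\widehat N$.
\end{lemma}

\begin{proof}
On homotopy groups the map is the usual Chern character. This is an
isomorphism that takes the Adams eigenspaces to the weight components
\cite{Blo,Lev}. The map is $P$-equivariant, where $P$ acts on $\widehat A$
through the ring map $e^{c_1}\colon\Q[P]\to\widehat\Lambda$. This ring map is
an equivalence, since both sides have homotopy the exterior algebra on
$F^\times_\Q$ and it is an isomorphism in degree one. The terms of weight $w$
in $\Lambda$, $A$ and $N$ are $w$-connective, so the products over $w$ are also
sums. Thus $K_{hP}\simeq\widehat A\otimes_{\widehat\Lambda}\Q\simeq\widehat N$.
\end{proof}

We now divide $\Ucal M$ by the action of $P$, and then by its part of weight
one. Define
\[
B'=(\Ucal M)_{hP},\qquad B=B'\otimes_{\Sym(B'_1)}\Q,
\]
where the orbits are formed in the category of graded algebras. We write $e$
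also for the composite $R\to\Ucal M\to B$.

\begin{proposition}\label{prop: B}
The graded algebra $B$ has the following properties.
\begin{enumerate}
\item $B_1\simeq0$, and $H^jQ(B)=0$ for $j\ge2$.
\item The map $e$ induces isomorphisms $\Gcal_w\to H^1Q(B)_w$ for $w\ge2$.
\item There is a map of graded algebras $B\to N$ that is surjective on
cohomology.
\end{enumerate}
\end{proposition}

\begin{proof}
By construction $B_1\simeq0$. Since $Q$ preserves colimits,
Proposition~\ref{prop: indecomposables} gives
\[
Q(B)_w\simeq(K/\Rcal_{w-1}K)_{hP}\qquad\text{for }w\ge2 .
\]
The group $P$ is connected, so taking orbits changes neither the connectivity
nor the lowest homotopy group. Parts (1) and (2) now follow from
Corollary~\ref{cor: connective}.

For (3), note that $P$ acts on $\Pol(N)$ through the contractible group
$\Omega^\infty N_1$. So the composite $M\to\Pol(A)\to\Pol(N)$ is
$P$-invariant, and its adjoint $\Ucal M\to N$ factors through~$B'$. It factors
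further through $B$, because $N_1\simeq0$. For $w\ge1$, naturality of $\ch_w$
gives a composite
\[
K_{hP}\longrightarrow\left((\Ucal M)_w\right)_{hP}\longrightarrow B_w
\longrightarrow N_w ,
\]
which is the component of weight $w$ of the equivalence in
Lemma~\ref{lem: character}. Hence $B_w\to N_w$ is surjective on homotopy
groups.
\end{proof}

\section{The weight filtration and the stable rank filtration}
\label{sec: main}

In this section we prove our main results, assuming the following theorem. Its
proof occupies Sections~\ref{sec: strategy} and~\ref{sec: chessboard}.

\begin{theorem}\label{thm: coalgebra}
\CoalgebraText
\end{theorem}

There are two steps. First we transfer the vanishing from $\Gbar$ to $N$,
through the algebra $B$. Then we use it to lift most of the free resolution of
$A$ into a low stage of the rank filtration.

We begin with the function $\nu$. Give the lattice point
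$(d,m)\in\mathbb Z_{>0}^2$ the weight $d+m$. Then $\nu(j)$ is the least total
weight of $j$ distinct such points. The integral of $x+y$ over the square
$[d-1,d]\times[m-1,m]$ is $d+m-1$. Among regions of area $j$ in the positive
quadrant, the integral of $x+y$ is least on the triangle $x+y\le\sqrt{2j}$.
Therefore
\begin{equation}\label{eq: nu}
\nu(j)-j\ge\tfrac13(2j)^{3/2}.
\end{equation}

\begin{definition}
Let $\mu$ be a nondecreasing function from the positive integers to
$\mathbb N\cup\{\infty\}$. A weight-graded complex is \emph{$\mu$-bounded} if
its cohomology in codegree $j$ and weight $w$ vanishes whenever $j\ge1$ and
$w<\mu(j)$.
\end{definition}

\begin{lemma}\label{lem: modules}
Let $C$ be a $\mu$-bounded graded algebra. Let $E$ be a semi-free $C$-module
whose generators have weight $\ge0$ and codegree $\le0$. Then $E$ is
$\mu$-bounded.
\end{lemma}

\begin{proof}
It suffices to treat a free module on one generator, of weight $a\ge0$ and
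codegree $-b\le0$. Its cohomology in codegree $j$ and weight $w$ is
$H^{j+b}(C)_{w-a}$. If $j\ge1$ and this is nonzero, then
$w\ge\mu(j+b)\ge\mu(j)$.
\end{proof}

\begin{proposition}\label{prop: transfer}
If $C^\bullet(\Gbar)$ is $\mu$-bounded, then so is $N$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop: B}(3), it suffices to show that $B$ is
$\mu$-bounded. Replace $R$ and $B$ by minimal models, say $B=(\Sym V,d)$. By
Proposition~\ref{prop: B}(1), the space $V$ lies in weights $\ge2$ and
codegrees $\le1$.

Let $I$ be the ideal generated by $V^{\le0}$. If $v\in V^{\le0}$, then $dv$ is
decomposable and has codegree at most one, so each of its terms has a factor
in $V^{\le0}$. Thus $I$ is a differential ideal, and $B/I$ is the exterior
algebra on~$V^1$. The map $R\to B/I$ kills the generators of weight one and
the generators of codegree $\le0$. By Theorem~\ref{thm: GKRW}, the remaining
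generators of $R$ are the spaces $\Gcal_w$ with $w\ge2$. By
Proposition~\ref{prop: B}(2), these map isomorphically onto $V^1$. It follows
that $B/I\cong C^\bullet(\Gbar)$.

The filtration of $B$ by powers of $I$ is finite in each weight. The quotient
$I^s/I^{s+1}$ is the $B/I$-module $B/I\otimes\Sym^sV^{\le0}$, which is
semi-free, as one sees by filtering the second factor by weight. The
proposition follows from Lemma~\ref{lem: modules}.
\end{proof}

Theorem~\ref{thm: coalgebra}, Proposition~\ref{prop: transfer}
and~\eqref{eq: nu} together prove our vanishing theorem.

\begin{theorem}\label{thm: units}
\UnitsText
\end{theorem}

We can now prove the main theorem.

\begin{theorem}\label{thm: rank}
\RankText
\end{theorem}

\begin{proof}
Let $\psi$ be the largest $j$ with $\nu(j)-j\le k$. Then $\psi\ge1$, and
$\psi\le\frac12(3k)^{2/3}$ by~\eqref{eq: nu}. If $k\le4$ then $\psi\le2$,
because $\nu(3)-3=5$. So it is enough to prove the inclusion for
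$r=k+\lceil\psi/2\rceil$.

Choose a minimal semi-free model $\Lambda\otimes H^*(N)$ for the
$\Lambda$-module $A$. Define the \emph{excess} of an element to be its
homological degree minus its weight. The algebra $\Lambda$ has excess zero,
and the differential lowers excess by one. Therefore the generators of excess
at most $k$ span a differential submodule $A'$, and $A'$ contains every
element of excess~$k$. In particular, the image of $\pi_*A'$ contains
$K^{(w)}_{w+k}(F)$ for every~$w$.

Consider a nonzero generator of $A'$, lying in $H^j(N)_a$. Its excess is
$a-j\le k$, so its degree is
\[
2a-j=2(a-j)+j\le 2k+j .
\]
If $j\ge1$, then $a\ge\nu(j)$ by Theorem~\ref{thm: units}, so
$\nu(j)-j\le k$ and $j\le\psi$. Thus $A'$ is built from free $\Lambda$-modules
on generators of degree at most $2k+\psi\le2r$.

By Lemma~\ref{lem: character}, we have a map of $\Lambda$-modules
\[
A'\longrightarrow A\simeq K\longrightarrow K/\Rcal_rK .
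\]
Its target is $(2r+1)$-connective by Corollary~\ref{cor: connective}, so the
map is null. Hence $A'\to K$ lifts to $\Rcal_rK$, which proves the theorem.
\end{proof}

\begin{corollary}\label{cor: bar}
For every field, $H^i(\Q\otimes_A\Q)_w=0$ for $i>w/4$.
\end{corollary}

\begin{proof}
The bar construction $\Q\otimes_A\Q$ is the symmetric algebra on $Q(A)[1]$.
The part of $Q(A)[1]$ of weight one lies in codegree zero. In higher weights
$Q(A)\simeq Q(N)$, and $Q(N)[1]$ is a summand of $\Q\otimes_N\Q$. So it is
enough to prove the statement with $N$ in place of~$A$. We have
$\nu(j)\ge4(j-1)$ for all $j$, so a nonzero class in $H^j(N)_a$ satisfies
$j-1\le a/4$. The bar spectral sequence now gives the result.
\end{proof}

\begin{remark}\label{rem: exact}
Suppose that $H^j(\Gbar)=0$ for all $j\ge2$. Then
Proposition~\ref{prop: transfer} gives $H^j(N)=0$ for $j\ge2$. The proof of
Theorem~\ref{thm: rank} applies with $\psi=1$, and gives $r=k+1$ for all~$k$.
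The proof of Corollary~\ref{cor: bar} gives vanishing for all $i>0$.
\end{remark}

\section{Strategy and proof of the vanishing theorem for $\Gbar$}
\label{sec: strategy}

We turn to Theorem~\ref{theorem-placeholder}\label{theorem-placeholder}%
\ignorespaces
\end{document}
```

The listing above breaks off at Section 6. The remainder of the paper follows; it replaces everything from that section heading onward.

```latex
\section{Strategy and proof of the vanishing theorem for $\Gbar$}
\label{sec: strategy}

We turn to Theorem~\ref{thm: coalgebra}, which says that $C^\bullet(\Gbar)$ is
$\nu$-bounded. The strategy is to simplify the cobracket twice. The first
simplification replaces $\Gbar$ by a Lie coalgebra $\Ecal$ that is graded by
lattice points. The second separates the rays of the lattice, and leaves a
tensor coalgebra on each ray. For these we have the following estimate, which
is proved in Section~\ref{sec: chessboard}.

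\begin{proposition}\label{prop: words}
Let $W$ be a rational vector space. Make $\bigoplus_{n\ge1}W^{\otimes n}$ a
Lie coalgebra by setting $\delta(u)=\sum u'\wedge u''$, summed over the
factorizations $u=u'u''$ into nonempty words. Then its cohomology $H^j$
vanishes in tensor length $n$ unless $n\ge1+2+\cdots+j$.
\end{proposition}

We first record three consequences of Theorem~\ref{thm: KRS}.

\begin{lemma}\label{lem: relations}
The following statements hold in $\Gbar$.
\begin{enumerate}
\item $\Cor(a,0,\ldots,0)=0$.
\item Correlators are invariant under multiplication of all entries by
$\lambda\in F^\times$.
\item $\Gbar$ is spanned by correlators with exactly one entry equal to zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the weight $n$ is at least two. For (1), take
$x_1=\cdots=x_n=0$ in a shuffle relation. For (2), apply
Theorem~\ref{thm: KRS}(3) with $x=\lambda y$. Every term is
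$\pm\Cor(0,\lambda,\ldots,\lambda)$, which vanishes by translation and~(1).
For (3), apply Theorem~\ref{thm: KRS}(3) with $y$ arbitrary and with $x$ a
tuple of distinct elements such that $x_0=0$. Then every $z_i$ is nonzero.
\end{proof}

For $d,m\ge1$ and $x_1,\ldots,x_d\in F^\times$, put $a_i=x_1\cdots x_i$ (so
$a_0=1$) and define
\[
E(x_1,\ldots,x_d;m)=\Cor(\underbrace{0,\ldots,0}_m,a_0,\ldots,a_d)\in\Gbar_{d+m}.
\]
Let $D_d\subseteq\Gbar$ be spanned by these elements with at most $d$ letters
$x_i$, and let $D_0=0$. Lemma~\ref{lem: relations} gives two facts.
\begin{itemize}
\item A correlator with $d+1$ nonzero entries, whose zeros form a single
nonempty block in the cyclic order, lies in $D_d$.
\item Every element of weight $s$ lies in $D_{s-1}$.
\end{itemize}

\begin{lemma}\label{lem: depth}
Modulo $\sum_{a+b<d}D_a\wedge D_b$, we have
\begin{equation}\label{eq: depth}
\delta E(x_1,\ldots,x_d;m)\equiv\sum_{r=1}^{d-1}\sum_{i=1}^{m-1}
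E(x_{r+1},\ldots,x_d;i)\wedge E(x_1,\ldots,x_r;m-i).
\end{equation}
\end{lemma}

\begin{proof}
Arrange the entries of the correlator around a circle. A term in
Theorem~\ref{thm: KRS}(4) is given by cutting from one entry to a gap not
adjacent to it. The chosen entry belongs to both factors. In each factor the
zeros, if there are any, still form a single block. There are three cases.

Suppose that the chosen entry is zero. Then the $d+1$ nonzero entries are
divided between the two factors. If one factor receives none, it vanishes.
Otherwise the term lies in $D_a\wedge D_b$ with $a+b=d-1$.

Suppose that the chosen entry is $a_r$, and that the gap does not lie between
two zeros. Then one factor has no zeros. If it has $s+1$ entries, it has
weight $s$ and so lies in $D_{s-1}$. The other factor has $d+1-s$ nonzero
entries, and so lies in $D_{d-s}$. The indices again add up to $d-1$.

Finally, suppose that the chosen entry is $a_r$, and that the gap lies after
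the $i$-th zero, where $1\le i\le m-1$. The term is
\[
\Cor(a_r,\ldots,a_d,\underbrace{0,\ldots,0}_i)\wedge
\Cor(a_r,\underbrace{0,\ldots,0}_{m-i},a_0,\ldots,a_{r-1}).
\]
It vanishes if $r=0$ or $r=d$. Otherwise, after rotating and rescaling, it is
the corresponding term of~\eqref{eq: depth}.
\end{proof}

Let $\Ecal$ be the vector space with a basis of symbols $[x_1,\ldots,x_d;m]$,
for $d,m\ge1$ and $x_i\in F^\times$. Give such a symbol the bidegree $(d,m)$
and the weight $d+m$. Define a cobracket on $\Ecal$ by the right side
of~\eqref{eq: depth}. This is the antisymmetrization of a coassociative
coproduct, so $\Ecal$ is a Lie coalgebra. Lemma~\ref{lem: depth} says that $D$
is a filtration of $\Gbar$ as a Lie coalgebra, and that there is a surjection
of Lie coalgebras $\Ecal\to\gr^D\Gbar$.

\begin{lemma}\label{lem: rays}
The algebra $C^\bullet(\Ecal)$ is $\nu$-bounded.
\end{lemma}

\begin{proof}
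Define the \emph{length} of a monomial in $C^\bullet(\Ecal)$ to be the sum of
the Euclidean lengths of the bidegrees of its factors. In each weight only
finitely many lengths occur. The differential splits a bidegree as a sum of
two vectors. By the triangle inequality it does not decrease length, and it
preserves length exactly when the two vectors are proportional. So length
defines a filtration whose associated graded complex is
\[
\bigotimes_vC^\bullet(\Ecal_v).
\]
Here $v$ ranges over the primitive vectors in $\mathbb Z_{>0}^2$, and
$\Ecal_v$ is spanned by the symbols whose bidegrees are multiples of~$v$, with
the part of the cobracket that stays on this ray. If $v=(d,m)$, then up to the
sign of the cobracket, $\Ecal_v$ is the Lie coalgebra of
Proposition~\ref{prop: words} for $W=\Q[F^\times]^{\otimes d}$. Its part of
tensor length $n$ has bidegree~$nv$.

By the K\"unneth theorem, the cohomology of the associated graded complex in
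codegree $j$ is spanned by products of classes in the groups
$H^{j_v}(\Ecal_v)$, with $\sum_vj_v=j$. By Proposition~\ref{prop: words}, the
weight of a nonzero class in $H^{j_v}(\Ecal_v)$ is at least the total weight
of the points $v,2v,\ldots,j_vv$. As $v$ varies, these are $j$ distinct
lattice points. So a nonzero product has weight at least $\nu(j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: coalgebra}]
Let $Z$ be the kernel of $\Ecal\to\gr^D\Gbar$. The relative indecomposables of
the map
\[
C^\bullet(\Ecal)\longrightarrow C^\bullet(\gr^D\Gbar)
\]
consist of $Z$ in codegree zero. A relative minimal model therefore has the
form $C^\bullet(\Ecal)\otimes\Sym Z$, which is semi-free over
$C^\bullet(\Ecal)$ on generators of codegree zero. By Lemmas~\ref{lem: modules}
and~\ref{lem: rays}, the algebra $C^\bullet(\gr^D\Gbar)$ is $\nu$-bounded. It
is the associated graded complex of a filtration of $C^\bullet(\Gbar)$ that is
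finite in each weight, so $C^\bullet(\Gbar)$ is $\nu$-bounded as well.
\end{proof}

\begin{remark}
The bound in Lemma~\ref{lem: rays} is attained, because the symbols
$[1,\ldots,1;m]$ span a summand of $\Ecal$ with zero cobracket. Any
improvement must use further relations among correlators.
\end{remark}

\section{The cohomology of a tensor coalgebra}
\label{sec: chessboard}

It remains to prove Proposition~\ref{prop: words}. The complex in question is
a cycle-free chessboard complex, as studied by Ault~\cite{Aul} and by
Vre\'cica and \v Zivaljevi\'c~\cite{VZ}. We compare its Laplacian with that of
the full chessboard complex, whose spectrum was found by Friedman and
Hanlon~\cite{FH}. We need only a lower bound for the latter, and we include a
direct proof.

Let $X_n$ be the simplicial complex whose faces are the sets of directed edges
$(a,b)$, with $a,b\in\{1,\ldots,n\}$, that have distinct tails and distinct
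heads. Loops are allowed, and we include the empty face. Each face is a
disjoint union of directed paths and cycles covering $\{1,\ldots,n\}$, where
an isolated vertex counts as a path. Let $\Omega_n\subset X_n$ consist of the
faces without cycles. We use real chains, with the oriented faces as an
orthonormal basis. Write $\partial$ for the boundary operator of $X_n$, and
$\partial^*$ for its adjoint.

\begin{lemma}\label{lem: laplacian}
If $z$ is a combination of faces of $X_n$ with $k$ edges, then
\[
\|\partial z\|^2+\|\partial^*z\|^2\ge\left((n-k)^2-k\right)\|z\|^2 .
\]
\end{lemma}

\begin{proof}
A face $\sigma$ with $k$ edges lies in $(n-k)^2$ faces with $k+1$ edges. Hence
\[
(\partial^*\partial+\partial\partial^*)\sigma
=\left(k+(n-k)^2\right)\sigma+\sum\sigma' .
\]
The sum is over the oriented faces $\sigma'$ obtained by replacing one edge of
$\sigma$ by a different edge with the same tail or the same head, in the same
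position in the ordering. Any other replacement of one edge gives a face whose
union with $\sigma$ is a face, and its contributions to $\partial^*\partial$
and $\partial\partial^*$ cancel.

Let $\partial_t$ be defined like $\partial$, except that it records the tail
of the edge removed, and so takes values in the space spanned by pairs
(face, vertex). Then $\partial_t^*\partial_t\sigma$ is $k\sigma$ plus the sum
of those $\sigma'$ in which the tail is unchanged. Define $\partial_h$ in the
same way using heads. We obtain
\[
\partial^*\partial+\partial\partial^*
=\left((n-k)^2-k\right)+\partial_t^*\partial_t+\partial_h^*\partial_h ,
\]
and the last two operators are positive semidefinite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: words}]
The part of tensor length $n$ of the Chevalley--Eilenberg complex is
$(L\otimes W^{\otimes n})_{\Sigma_n}$, where $L$ is the multilinear part for
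the letters $1,\ldots,n$. Coinvariants are exact over $\Q$, so it suffices to
show that $H^j(L)\ne0$ implies $n\ge j(j+1)/2$. We may extend scalars to the
real numbers.

The space $L^j$ is spanned by the products $u_1\wedge\cdots\wedge u_j$ of
words that together use each letter once. Joining each letter to its successor
turns such a product into a face of $\Omega_n$ with $k=n-j$ edges. The last
letters of the words are exactly the letters that are not tails. So an
ordering of the words, up to even permutations, determines an orientation of
the face. The differential cuts a word as $u'u''$, leaves $u''$ in its place,
and puts $u'$ at the front of the product. That is, it removes one edge and
moves its tail to the front of the list of last letters. Up to a sign
depending only on $j$, this is the simplicial boundary. Thus $L$ is the
augmented chain complex of~$\Omega_n$.

Suppose that $H^j(L)\ne0$. Then there is a nonzero harmonic chain $z$ on
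$\Omega_n$, made of faces with $k$ edges. So $\partial z=0$, and $\partial^*z$
has zero coefficient on every face of $\Omega_n$. Let $\tau$ be a face on
which $\partial^*z$ is nonzero. Some face $\tau-e$ lies in $\Omega_n$, so
$\tau$ has exactly one cycle, say of length~$\ell$. The coefficient of $\tau$
is a signed sum of the numbers $z(\tau-e)$, where $e$ ranges over this cycle.
By the Cauchy--Schwarz inequality, its square is at most
$\ell\sum_ez(\tau-e)^2$.

Each pair $(\tau,e)$ arises from the face $\sigma=\tau-e$ by closing up one of
its paths, and that path has $\ell$ vertices. The paths of $\sigma$ have $n$
vertices in all. Summing over $\tau$ gives
$\|\partial^*z\|^2\le n\|z\|^2$. Lemma~\ref{lem: laplacian} now yields
$j^2-(n-j)\le n$, which is the required inequality.
\end{proof}

\begin{thebibliography}{GKRW}

\bibitem[AL10]{AL10}
G.~Arone and K.~Lesh, \emph{Augmented $\Gamma$-spaces, the stable rank
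filtration, and a $bu$ analogue of the Whitehead conjecture}, Fund. Math.
\textbf{207} (2010), 29--70.

\bibitem[AL22]{AL22}
G.~Arone and K.~Lesh, \emph{The rank filtration via a filtered bar
construction}, Algebr. Geom. Topol. \textbf{22} (2022), 251--306.

\bibitem[Aul]{Aul}
S.~Ault, \emph{Symmetric homology of algebras}, arXiv:0902.1274.

\bibitem[Blo]{Blo}
S.~Bloch, \emph{Algebraic cycles and higher $K$-theory}, Adv. Math.
\textbf{61} (1986), 267--304.

\bibitem[BK]{BK}
S.~Bloch and I.~Kriz, \emph{Mixed Tate motives}, Ann. of Math. (2)
\textbf{140} (1994), 557--605.

\bibitem[Bol]{Bol}
V.~Bolbachan, \emph{On Goncharov's conjecture in next to Milnor degree},
preprint, 2024.

\bibitem[CRR]{CRR}
S.~Charlton, D.~Radchenko and D.~Rudenko, \emph{Multiple polylogarithms and
the Steinberg module}, preprint, 2025.

\bibitem[FH]{FH}
J.~Friedman and P.~Hanlon, \emph{On the Betti numbers of chessboard
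complexes}, J. Algebraic Combin. \textbf{8} (1998), 193--203.

\bibitem[GKRW]{GKRW}
S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{$E_\infty$-cells and
general linear groups of infinite fields}, arXiv:2005.05620.

\bibitem[Gon95]{Gon95}
A.~B. Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic
cohomology}, Adv. Math. \textbf{114} (1995), 197--318.

\bibitem[Gon01]{Gon01}
A.~B. Goncharov, \emph{The dihedral Lie algebras and Galois symmetries of
$\pi_1^{(l)}(\mathbb P^1-(\{0,\infty\}\cup\mu_N))$}, Duke Math. J.
\textbf{110} (2001), 397--487.

\bibitem[GR]{GR}
A.~B. Goncharov and D.~Rudenko, \emph{Motivic correlators, cluster varieties
and Zagier's conjecture on $\zeta_F(4)$}, arXiv:1803.08585.

\bibitem[KRS1]{KRS1}
A.~Kupers, D.~Rudenko and I.~Sierra, \emph{The Goncharov Lie coalgebra of a
field}, arXiv:2606.23863.

\bibitem[KRS2]{KRS2}
A.~Kupers, D.~Rudenko and I.~Sierra, \emph{Mixed Tate motives over number
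fields}, arXiv:2608.26392.

\bibitem[KS]{KS}
A.~Kupers and I.~Sierra, \emph{The stable rank conjecture of Rognes is false},
arXiv:2612.31285.

\bibitem[Lev]{Lev}
M.~Levine, \emph{Bloch's higher Chow groups revisited}, Ast\'erisque
\textbf{226} (1994), 235--320.

\bibitem[Pus]{Pus}
O.~Pushin, \emph{Higher Chern classes and Steenrod operations in motivic
cohomology}, $K$-Theory \textbf{31} (2004), 307--321.

\bibitem[Rog92]{Rog92}
J.~Rognes, \emph{A spectrum level rank filtration in algebraic $K$-theory},
Topology \textbf{31} (1992), 813--845.

\bibitem[Rog21]{Rog21}
J.~Rognes, \emph{The weight and rank filtrations}, arXiv:2110.12264.

\bibitem[VZ]{VZ}
S.~Vre\'cica and R.~\v Zivaljevi\'c, \emph{Cycle-free chessboard complexes and
symmetric homology of algebras}, arXiv:0710.5252.

\end{thebibliography}

\end{document}
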